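\documentclass[envcountsame]{llncs}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\PPAD}{\mathcal{PPAD}}
\newcommand{\NP}{\mathcal{NP}}

\begin{document}
\title{Games with One Positive Eigenvalue:\\ A Polynomial Time Algorithm and a Dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Bimatrix games of rank one can be solved in polynomial time. We show that the parameter behind this fact is the number of positive eigenvalues of the total payoff, viewed as a quadratic form. When this number is at most one, we compute an exact equilibrium in polynomial time for symmetric games, polymatrix games and, more generally, affine variational inequalities over polytopes. The rank may be arbitrary and the game may be degenerate. We then show that the condition is best possible. For every fixed symmetric matrix $H$ with at least two positive eigenvalues, it is $\PPAD$-complete to find a Nash equilibrium, symmetric or not, of a symmetric game whose payoff matrices add up to $H$ bordered by zeros. In particular, this holds for symmetric games that are zero-sum outside two cells. This settles the symmetric ranks $2$ to $5$, left open by Mehta, and it contains the case of rank-2 bimatrix games, for which hardness had been claimed. Finally, we prove that deciding whether a rank-1 game has a second equilibrium is $\NP$-complete.
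\end{abstract}

\section{Introduction}
A Nash equilibrium is a choice of mixed strategies from which no single player wishes to depart. Nash \cite{nash} proved that every finite game has one, and that a symmetric game has one in which all players use the same strategy. A game of two players is given by a pair of payoff matrices $(A,B)$, and it is symmetric if $B=A^T$. Computing an equilibrium of such a bimatrix game is $\PPAD$-complete \cite{pap,dgp,cdt}, whereas the zero-sum case $A+B=0$ is a linear program (LP) \cite{dan}. It is natural to ask how far one may move away from zero-sum games before the problem becomes hard.

Kannan and Theobald \cite{kan} proposed to measure this distance by the rank of $A+B$, and they gave an approximation scheme for every fixed rank. Adsul, Garg, Mehta and Sohoni \cite{agms} found an exact equilibrium of a rank-1 game in polynomial time, by binary search over a parametrized LP, and asked whether higher fixed ranks are also tractable. Their algorithm has been extended to degenerate games \cite{agmss}, to rank-1 games on polytopes \cite{gjm}, to games that are strategically equivalent to rank-1 games \cite{hey}, and to symmetric equilibria of symmetric rank-1 games \cite{mvy}. All of these extensions keep the rank equal to one. A different tractable family consists of the monotone problems, which reduce to convex quadratic programming \cite{cps} and include zero-sum polymatrix games \cite{ccdp}.

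On the negative side, Mehta \cite{meh} proved $\PPAD$-hardness for bimatrix games of rank at least $3$, and for symmetric equilibria of symmetric games of rank at least $6$. She left open bimatrix games of rank $2$ and symmetric games of ranks $2$ to $5$. A claim that bimatrix games of rank $2$ are $\PPAD$-hard is reported in \cite{agmss}. To our knowledge it is due to Chen, Paparas and collaborators, and no proof has been published. We know of no later result on the symmetric ranks.

One may also ask for all the equilibria of a game. For rank-1 games there are path-following algorithms that enumerate them \cite{the,agms,agmss}, and their number may be exponential \cite{vs}. For unrestricted bimatrix games, it is already $\NP$-complete to decide whether there is a second equilibrium \cite{gz}.

\medskip
\noindent{\bf Our contributions.}
The total payoff of a game is a quadratic form in the strategies. We call the number of its positive eigenvalues, along the directions in which the strategies can move, the {\em positive inertia} of the game. For a bimatrix game the form is $x^T(A+B)y$, and the positive inertia is at most the rank. For symmetric and polymatrix games it may be one while the rank is arbitrarily large.

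In Section \ref{algo} we compute an exact equilibrium in polynomial time whenever the positive inertia is at most one (Theorem \ref{th_alg}). This contains the rank-1 theorem of \cite{agms} and the monotone case. It also covers new classes, such as symmetric games $(S,S^T)$ in which $S+S^T$ has one positive and any number of negative eigenvalues, and a many-player version of rank-1 games.

In Section \ref{hard} we show that no weaker condition on the sum of the payoff matrices will do. Fix a matrix, and consider the games whose sum is this matrix bordered by zero rows and columns. We determine the complexity of every such class (Theorem \ref{th_dich}). For bimatrix games, an equilibrium can be found in polynomial time if the fixed matrix has rank at most one. For symmetric games, the same is true if it has at most one positive eigenvalue. In every other case the problem is $\PPAD$-complete. Thus hardness begins with symmetric games that differ from a zero-sum game in two diagonal cells, even if a non-symmetric equilibrium is accepted as an answer.

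The proof rests on two reductions. The first, given in Section \ref{embed}, turns a game on polytopes into a bimatrix game without changing the sum of the payoff matrices. The second, given in Section \ref{negative}, removes all negative eigenvalues by replacing them with a small LP.

In Section \ref{unique} we use the first reduction again, to show that deciding the existence of a second equilibrium is $\NP$-complete for every non-zero fixed matrix (Theorem \ref{th_uniq}). Consequently, the equilibria of rank-1 games cannot be enumerated in output-polynomial time unless $\mathcal P=\NP$.

\section{Games and Nash Equilibrium}
\subsection{Preliminaries}\label{prel}
{\bf Notations.} Vectors are columns, $\one$ is the all-ones vector and $I$ is the identity matrix. We write $C\oplus0$ for any matrix obtained from $C$ by appending zero rows and zero columns. All input data are rational, and $\mathcal L$ is their bit length. A {\em polytope} is non-empty and bounded, and is given in the form
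\begin{equation}\label{polytopes}
\begin{array}{c}
X=\{x\in\R^m \mid x\ge0,\ Ex\le e\},\qquad Y=\{y\in\R^n\mid y\ge0,\ Fy\le f\},\\[2pt]
Z=\{z\mid z\ge 0,\ Gz\le h\}.
\end{array}
\end{equation}
An equation is written as two inequalities. A {\em box} is a polytope given by inequalities $0\le x_i\le\rho_i$ with all $\rho_i>0$.

In a {\em bilinear game} $(X,Y,A,B,a,b)$ (cf. \cite{gjm}), the row-player picks $x\in X$ and receives $x^T(Ay+a)$, and the column-player picks $y\in Y$ and receives $y^T(B^Tx+b)$. An {\em equilibrium} is a pair of mutual best responses. Adding to a player's payoff a term that depends only on the opponent's strategy does not change the equilibria. We call $A+B$ the {\em sum} of the game and $\rank(A+B)$ its {\em rank}. Bimatrix games are the case where $X$ and $Y$ are the standard simplices and $a$ and $b$ are zero.

The game is {\em symmetric} if $X=Y=Z$, $A=B^T=S$ and $a=b=c$. We then denote it by $(Z,S,c)$. For $z\in Z$ let
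\[
\gap(z)=\max_{z'\in Z}\ (z'-z)^T(Sz+c)\ \ge\ 0 .
\]
The pair $(z,z)$ is an equilibrium iff $\gap(z)=0$, and in that case we call $z$ a {\em symmetric equilibrium}. These are the solutions of an affine variational inequality over $Z$, and one exists by Kakutani's theorem.

\begin{definition}
Let $T$ be the linear span of $\{z-z'\mid z,z'\in Z\}$. The {\em positive inertia} of $(Z,S,c)$ is the largest dimension of a subspace of $T$ on which the form $z^TSz$ is positive definite.
\end{definition}

The positive inertia is at most the number of positive eigenvalues of $S+S^T$. The next lemma relates it to the rank.

\begin{lemma}\label{le_stack}
Given a bilinear game, let $Z=X\times Y$, $S=\left[\begin{smallmatrix}0&A\\ B^T&0\end{smallmatrix}\right]$ and $c=(a,b)$. The equilibria of the game are the symmetric equilibria of $(Z,S,c)$, and the positive inertia of $(Z,S,c)$ is at most $\rank(A+B)$.
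\end{lemma}
\begin{proof}
For $z=(x,y)$, maximizing $z'^T(Sz+c)$ over $X\times Y$ splits into the two best response problems. The form $z^TSz=x^T(A+B)y$ vanishes on the subspace $(A+B)y=0$, whose codimension is $\rank(A+B)$. \qed
\end{proof}

We use the following standard facts.
\begin{itemize}
\item[$F_1$.] An LP and its dual can be solved exactly in polynomial time, and their vertices and optimal values have polynomial bit length \cite{sch}. In particular, a basis of $T$ can be computed in polynomial time.
\item[$F_2$.] An exact minimizer of a convex quadratic function over a polyhedron, if one exists, can be computed in polynomial time \cite{ktk}.
\item[$F_3$.] By symmetric Gaussian elimination, a quadratic form on a rational subspace can be diagonalized over the rationals in polynomial time. This writes it as $\sum_j d_j(\ell_j^Tz)^2$, with linear forms that are independent on the subspace. By Sylvester's law, the number of positive $d_j$ is the largest dimension of a subspace on which the form is positive definite.
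\end{itemize}

A point of exponentially small gap can be rounded to an exact equilibrium. This is the usual rounding argument for linear complementarity problems (see \cite{kmy,cdt}), and we include it for completeness.

\begin{lemma}\label{le_round}
Given $(Z,S,c)$, one can compute a rational $\epsilon_0>0$ of bit length $poly(\mathcal L)$ with the following property. From any rational $z\in Z$ with $\gap(z)\le\epsilon_0$, a symmetric equilibrium can be computed in time polynomial in $\mathcal L$ and the bit length of $z$.
\end{lemma}
\begin{proof}
Let $\mathcal R=\{(z,\pi)\ge0\mid Gz\le h,\ G^T\pi\ge Sz+c\}$. Consider the pairs $\big(z_i,(G^T\pi-Sz-c)_i\big)$ and $\big(\pi_j,(h-Gz)_j\big)$, and let $\nu$ be their number. Their members are non-negative on $\mathcal R$, and their products add up to $h^T\pi-z^T(Sz+c)$. By LP duality, for a fixed $z\in Z$ the minimum of this quantity over $\pi$ is $\gap(z)$.

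Select one member from each pair, and minimize the sum of the selected members over $\mathcal R$. By $F_1$ there is a computable $\Delta=2^{poly(\mathcal L)}$, independent of the selection, such that the minimum is either $0$ or at least $1/\Delta$. Put $\epsilon_0=(2\nu\Delta)^{-2}$.

Given $z$ with $\gap(z)\le\epsilon_0$, compute an optimal $\pi$ and select the smaller member of each pair. Each selected member is at most $\sqrt{\epsilon_0}$, so their sum is less than $1/\Delta$. Hence the minimum for this selection is $0$. At a minimizer all the products vanish, so its $z$-part has gap zero. \qed
\end{proof}

\subsection{From Bilinear Games to Bimatrix Games}\label{embed}
We now remove the constraints of a bilinear game by letting each player choose the Lagrange multipliers for the constraints of the opponent. The construction follows the pattern of the reductions from LP to zero-sum games \cite{dan,adl}. What matters for us is that the sum of the game is preserved exactly.

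\begin{lemma}\label{le_embed}
Given a bilinear game $\mathcal G$, one can construct in polynomial time a bimatrix game $(\hat A,\hat B)$ and a linear map with the following properties.
\begin{enumerate}
\item $\hat A+\hat B=(A+B)\oplus0$, and $(\hat A,\hat B)$ is symmetric if $\mathcal G$ is.
\item The map takes the equilibria of $(\hat A,\hat B)$ onto those of $\mathcal G$. If $X$ and $Y$ are boxes, then it is a bijection between the two sets of equilibria.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\rho$ be an integer that bounds the $1$-norm on $X$ and on $Y$, and let $R=\rho+2$. For $y\ge0$ with $\|y\|_1\le R$, put $g=Ay+a$ and consider the dual LPs
\begin{equation}\label{br}
\max\{g^Tx\mid x\in X\}=\min\{e^T\pi\mid \pi\ge0,\ E^T\pi\ge g\}.
\end{equation}
The minimum is attained at a basic solution, whose norm is at most $2^{poly(\mathcal L)}$ by Cramer's rule, uniformly in $y$. Multiplying $(E,e)$ by a positive integer leaves $X$ unchanged and divides the dual solutions by that integer. We may therefore assume that (\ref{br}) always has an optimal $\pi$ with $\|\pi\|_1\le1$. We multiply $(F,f)$ by the same integer, chosen so large that the analogous statement holds for maximizing $g'=B^Tx+b$ over $Y$, whenever $x\ge0$ and $\|x\|_1\le R$.

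Define
\[
A_0=\left[\begin{array}{ccc}A&-E^T&0\\ F&0&0\\ 0&0&0\end{array}\right],\qquad
B_0=\left[\begin{array}{ccc}B&E^T&0\\ -F&0&0\\ 0&0&0\end{array}\right],
\]
where the last block row and the last block column have size one. Let $\hat a=(a,-f,0)$, $\hat b=(b,-e,0)$ and $K=(\hat a\one^T-\one\hat b^T)/R$, and put $\hat A=A_0+K$ and $\hat B=B_0-K$. Then $\hat A+\hat B=(A+B)\oplus0$. If $\mathcal G$ is symmetric, then $B_0=A_0^T$ and $K^T=-K$. This proves the first part.

Scale the mixed strategies to total mass $R$, and write them as $\hat x=(x,\sigma,x_0)$ and $\hat y=(y,\pi,y_0)$. The linear map is $(\hat x,\hat y)\mapsto(x,y)$. Up to multiples of $\one$, the payoff vectors $\hat A\hat y$ and $\hat B^T\hat x$ are
\[
v=(g-E^T\pi,\ Fy-f,\ 0)\qquad\mbox{and}\qquad v'=(g'-F^T\sigma,\ Ex-e,\ 0).
\]
Let $\tau\ge0$ and $\tau'\ge0$ be their largest entries.

\begin{claim}
At an equilibrium of $(\hat A,\hat B)$ we have $\tau=\tau'=0$.
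\end{claim}
\begin{proof}
At an equilibrium, $\hat x^Tv=R\tau$ and $\hat y^Tv'=R\tau'$. Adding these gives
\begin{equation}\label{tau}
R(\tau+\tau')=(g^Tx-e^T\pi)+(g'^Ty-f^T\sigma).
\end{equation}
Let $x^*$ and $\pi^*$ be optimal in (\ref{br}), with $\|\pi^*\|_1\le1$. Then
\[
\begin{array}{rclcl}
\rho\tau&\ge& x^{*T}(g-E^T\pi)&\ge& g^Tx^*-e^T\pi,\\[2pt]
\tau'&\ge&\pi^{*T}(Ex-e)&\ge& g^Tx-g^Tx^* .
\end{array}
\]
So the first bracket in (\ref{tau}) is at most $\rho\tau+\tau'$. In the same way, the second is at most $\rho\tau'+\tau$. Hence $R(\tau+\tau')\le(\rho+1)(\tau+\tau')$, and the claim follows. \qed
\end{proof}

By the claim, $(\hat x,\hat y)$ is an equilibrium iff $v\le0$, $v'\le0$ and $\hat x^Tv=\hat y^Tv'=0$. These are the feasibility and complementary slackness conditions for $(x,\pi)$ in (\ref{br}), and for $(y,\sigma)$ in the analogous LPs of the column-player. Hence every equilibrium of $(\hat A,\hat B)$ maps to an equilibrium of $\mathcal G$.

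Conversely, given an equilibrium $(x,y)$ of $\mathcal G$, choose optimal dual solutions $\pi$ and $\sigma$ of norm at most one, and put the remaining mass on $x_0$ and $y_0$. This gives an equilibrium of $(\hat A,\hat B)$. For a box, the optimal dual solution in (\ref{br}) is unique, since $\pi_i=\max\{0,g_i\}/E_{ii}$. So for boxes the pair $(x,y)$ determines $(\hat x,\hat y)$. \qed
\end{proof}

Since arbitrary constraints are now available, we can prescribe the sum.

\begin{proposition}\label{pr_sum}
Suppose we are given a bilinear game $\mathcal G$ and a factorization $A+B=P^TCQ$. One can construct in polynomial time a bimatrix game with sum $C\oplus0$, and a linear map that takes its equilibria to equilibria of $\mathcal G$. If $\mathcal G$ and $C$ are symmetric and $P=Q$, then the bimatrix game is symmetric.
\end{proposition}
\begin{proof}
Choose vectors $\xi^0$ and $\eta^0$ such that $Px+\xi^0\ge0$ on $X$ and $Qy+\eta^0\ge0$ on $Y$. In the symmetric case take $\xi^0=\eta^0$. Let
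\[
X'=\{(\xi,x)\mid x\in X,\ \xi=Px+\xi^0\},\qquad Y'=\{(\eta,y)\mid y\in Y,\ \eta=Qy+\eta^0\},
\]
and let $K=(A-B)/2$. On $X'\times Y'$ define the payoffs
\[
\tfrac12\xi^TC(\eta-\eta^0)+x^TKy+a^Tx\qquad\mbox{and}\qquad \tfrac12(\xi-\xi^0)^TC\eta-x^TKy+b^Ty .
\]
We have $A=K+\frac12P^TCQ$ and $B=-K+\frac12P^TCQ$. Therefore each payoff differs from the corresponding payoff in $\mathcal G$ by a term that depends only on the opponent's strategy, and the two games have the same equilibria. The new game has sum $C\oplus0$, and it is symmetric under the stated conditions. Now apply Lemma \ref{le_embed}. \qed
\end{proof}

\section{One Positive Eigenvalue: A Polynomial Time Algorithm}\label{algo}
Let $(Z,S,c)$ have positive inertia at most one. Diagonalize $z^TSz$ on $T$ by $F_3$. If there is a positive coefficient, say $d_1$, put $\beta=d_1\ell_1$ and $\gamma=\ell_1$. Otherwise put $\beta=\gamma=0$. In both cases
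\begin{equation}\label{split}
S=M+\beta\gamma^T,\qquad\mbox{where}\quad z^TMz\le0\ \mbox{ for all }z\in T .
\end{equation}
As in \cite{agms}, we replace the linear form $\gamma^Tz$ by a parameter $\lambda$. Let $\mathcal G(\lambda)$ be the game $(Z,M,c+\lambda\beta)$.

\begin{lemma}\label{le_qp}
For rational $\lambda$, a symmetric equilibrium $OPT(\lambda)$ of $\mathcal G(\lambda)$ can be computed in time polynomial in $\mathcal L$ and the bit length of $\lambda$.
\end{lemma}
\begin{proof}
Consider the quadratic program
\[
\begin{array}{lll}
QP(\lambda):\quad&\min& h^T\pi-z^T(Mz+c+\lambda\beta)\\
&&z\in Z,\quad\pi\ge0,\quad G^T\pi\ge Mz+c+\lambda\beta .
\end{array}
\]
For a fixed $z$, the minimum over $\pi$ is the gap of $z$ in $\mathcal G(\lambda)$. Since a symmetric equilibrium exists, the optimal value is zero, and the $z$-part of every minimizer is a symmetric equilibrium. By (\ref{split}), the objective is convex once $z$ is expressed in coordinates of the affine hull of $Z$. So $F_2$ applies. \qed
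\end{proof}

If $z=OPT(\lambda)$ satisfies $\gamma^Tz=\lambda$, then it is a symmetric equilibrium of the given game. The next lemma shows that it is enough to get close to this equation from both sides. Let $\Omega=\max_Z\beta^Tz-\min_Z\beta^Tz$.

\begin{lemma}\label{le_mix}
Let $z^1$ and $z^2$ be symmetric equilibria of $\mathcal G(\lambda_1)$ and $\mathcal G(\lambda_2)$. Let $\theta\in[0,1]$, and suppose that $z=\theta z^1+(1-\theta)z^2$ satisfies $\gamma^Tz=\theta\lambda_1+(1-\theta)\lambda_2$. Then $\gap(z)\le\Omega|\lambda_1-\lambda_2|$ in the game $(Z,S,c)$.
\end{lemma}
\begin{proof}
Let $g^i=Mz^i+c+\lambda_i\beta$. The hypothesis gives $Sz+c=\theta g^1+(1-\theta)g^2$. Hence, for every $z'\in Z$,
\begin{align*}
(z'-z)^T(Sz+c)={}&\theta(z'-z^1)^Tg^1+(1-\theta)(z'-z^2)^Tg^2\\
&+\theta(1-\theta)(z^1-z^2)^T(g^1-g^2).
\end{align*}
The first two terms are non-positive. Since $z^1-z^2\in T$, we also have
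\begin{align*}
(z^1-z^2)^T(g^1-g^2)&=(z^1-z^2)^TM(z^1-z^2)+(\lambda_1-\lambda_2)\beta^T(z^1-z^2)\\
&\le\Omega|\lambda_1-\lambda_2| .
\end{align*}
The lemma follows. \qed
\end{proof}

The algorithm is given in Table \ref{a1}, where $\epsilon_0$ is the number from Lemma \ref{le_round}.

\begin{table}[!hbt]
\begin{center}
\begin{tabular}{|l|}\hline
{\bf SearchAndMix}($Z,S,c$)\\
\hspace{15pt}Compute $M,\beta,\gamma,\Omega$ and $\epsilon_0$;\\
\hspace{15pt}$\lambda_1\leftarrow\min_Z\gamma^Tz$; \ $\lambda_2\leftarrow\max_Z\gamma^Tz$;\\
\hspace{15pt}$z^1\leftarrow OPT(\lambda_1)$; \ $z^2\leftarrow OPT(\lambda_2)$;\\
\hspace{15pt}{\bf while} $\Omega(\lambda_2-\lambda_1)>\epsilon_0$\\
\hspace{30pt}$\lambda\leftarrow(\lambda_1+\lambda_2)/2$; \ $z\leftarrow OPT(\lambda)$;\\
\hspace{30pt}{\bf if} $\gamma^Tz\ge\lambda$ {\bf then} $(\lambda_1,z^1)\leftarrow(\lambda,z)$ {\bf else} $(\lambda_2,z^2)\leftarrow(\lambda,z)$;\\
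\hspace{15pt}{\bf endwhile}\\
\hspace{15pt}Find $\theta\in[0,1]$ with $\theta(\gamma^Tz^1-\lambda_1)+(1-\theta)(\gamma^Tz^2-\lambda_2)=0$;\\
\hspace{15pt}Round $\theta z^1+(1-\theta)z^2$ by Lemma \ref{le_round} and {\bf return} the result;\\
\hline
\end{tabular}
\end{center}
\caption{SearchAndMix Algorithm}\label{a1}
\end{table}

\begin{theorem}\label{th_alg}
If $(Z,S,c)$ has positive inertia at most one, then SearchAndMix returns an exact symmetric equilibrium in time $poly(\mathcal L)$.
\end{theorem}
\begin{proof}
The inequalities $\gamma^Tz^1\ge\lambda_1$ and $\gamma^Tz^2\le\lambda_2$ hold initially and are preserved by the loop. So $\theta$ exists. By Lemma \ref{le_mix} the point to be rounded has gap at most $\epsilon_0$, and by Lemma \ref{le_round} the output is a symmetric equilibrium.

The numbers $\Omega$ and $\epsilon_0$ and the initial pivots have polynomial bit length. Hence the loop runs $poly(\mathcal L)$ times, and every $\lambda$ that occurs has polynomial bit length. By Lemma \ref{le_qp}, each iteration takes polynomial time. \qed
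\end{proof}

In a {\em polymatrix game}, player $i$ picks a mixed strategy $x^i$ and receives $\sum_{j\ne i}x^{iT}A^{ij}x^j$. Let $Z$ be the product of the players' simplices, and let $S$ have blocks $A^{ij}$ and zero diagonal blocks. As in Lemma \ref{le_stack}, the Nash equilibria are the symmetric equilibria of $(Z,S,0)$.

\begin{corollary}\label{co_alg}
The following can be computed exactly in polynomial time.
\begin{enumerate}
\item An equilibrium of a bilinear game of rank at most one.
\item A symmetric equilibrium of a symmetric bimatrix game $(S,S^T)$, if $S+S^T$ has at most one positive eigenvalue as a form on the hyperplane $\one^Tz=0$.
\item An equilibrium of a polymatrix game, if $(Z,S,0)$ has positive inertia at most one. This holds in particular if there are vectors $\alpha^i$ such that $A^{ij}+(A^{ji})^T=\alpha^i\alpha^{jT}$ for all $i\ne j$.
\end{enumerate}
\end{corollary}
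\begin{proof}
Given Lemma \ref{le_stack} and Theorem \ref{th_alg}, only the last sentence needs proof. With $t_i=\alpha^{iT}x^i$ we have $z^TSz=\sum_{i<j}t_it_j=\frac12(\sum_it_i)^2-\frac12\sum_it_i^2$. This is non-positive on the subspace $\sum_it_i=0$, whose codimension is at most one. \qed
\end{proof}

\subsubsection{Comparison with Earlier Approaches.}
The first part of Corollary \ref{co_alg} is the theorem of \cite{agms}, in the generality of \cite{gjm,agmss}. The second part was known for rank one \cite{mvy} and for positive inertia zero \cite{cps}. In the second and third parts the rank is unbounded: take $S+S^T=\operatorname{diag}(1,-1,\dots,-1)$, or take many players with non-zero $\alpha^i$.

The parameter and the binary search are taken from \cite{agms}. There the subproblem is an LP, and the search ends by locating the edge of a path that carries an equilibrium. Here the subproblem is a convex quadratic program that absorbs all the negative eigenvalues. Lemma \ref{le_mix} takes the place of the analysis of the path, which is why no non-degeneracy assumption is needed.

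\section{Two Positive Eigenvalues and Hardness}\label{hard}
We first encode a fixed point problem as a bilinear game of rank two. We then turn this game into a symmetric game without negative eigenvalues, and finally apply Proposition \ref{pr_sum}.

\subsection{Circuits and Bilinear Games}
For a real number $s$ let $[s]=\min\{1,\max\{0,s\}\}$, and apply this to vectors coordinatewise. A {\em closed circuit} is a system of equations
\begin{equation}\label{circ}
u=[\,Wu+Ju+q\,],\qquad u\in\R^n,
\end{equation}
where $W$ is strictly lower triangular. We call $J$ the {\em feedback matrix}, and we call the entries of $Wu+Ju+q$ the {\em arguments}. Our source of hardness is the following result.

\begin{theorem}[Mehta \cite{meh}]\label{th_meh}
Given a circuit that computes a function from $[0,1]^2$ to itself, using rational constants, addition, $\max$ and multiplication by rational constants, it is $\PPAD$-hard to find an exact fixed point of the function.
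\end{theorem}

\begin{lemma}\label{le_closed}
It is $\PPAD$-hard to solve a closed circuit whose feedback matrix has rank two.
\end{lemma}
\begin{proof}
Take a circuit as in Theorem \ref{th_meh}. Compute a bound $\rho=2^{poly(\mathcal L)}$ on the absolute values of all its gates on inputs from $[0,1]^2$. Let $u_1,u_2$ be the inputs. Going through the gates in order, we express each gate as an affine function of the variables introduced so far. Only a gate $\max\{s,s'\}$ needs a new variable. For it we add the equation $u_i=[(s-s')/(2\rho)]$, and the value of the gate is $s'+2\rho u_i$.

The coefficients have polynomial bit length. Indeed, when they are written in terms of the inputs and the quantities $2\rho u_i$, they are at most $2^{poly(\mathcal L)}$, and their denominators divide the product of the denominators of the constants in the circuit.

Let two last variables $u_{n-1},u_n$ be the truncations of the two outputs. Close the circuit by $u_1=[u_{n-1}]$ and $u_2=[u_n]$. These two equations give the only two non-zero entries of $J$, and in every solution $(u_1,u_2)$ is a fixed point. \qed
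\end{proof}

Mehta \cite{meh} evaluates a circuit by an LP whose costs decrease rapidly along the circuit. The next lemma uses her idea, with the primal and dual variables confined to boxes.

\begin{lemma}\label{le_game}
Given a closed circuit, one can construct in polynomial time a bilinear game on boxes, with sum $J^T$, such that $u$ solves (\ref{circ}) iff $(u,y)$ is an equilibrium for some $y$. If all the arguments are negative at a solution $u$, then this $y$ is unique.
\end{lemma}
\begin{proof}
For $i=n,\dots,1$ let $\omega_i=1+\lceil2\sum_{j>i}|W_{ji}|\omega_j\rceil$. These integers have polynomial bit length. Let $X=[0,1]^n$ and $Y=\prod_i[0,2\omega_i]$, and let the payoffs be
\[
u^T\big((I-W)^Ty-\omega\big)\qquad\mbox{and}\qquad y^T(s-u),\quad\mbox{where } s=Wu+Ju+q .
\]
The sum of this game is $J^T$. The coefficient of $u_i$ in the first payoff is $y_i-\omega_i-\sum_{j>i}W_{ji}y_j$, and on $Y$ the last sum has absolute value at most $\omega_i-1$. So this coefficient is negative if $y_i=0$, and positive if $y_i=2\omega_i$.

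Let $(u,y)$ be an equilibrium. If $s_i<u_i$, then $y_i=0$ and hence $u_i=0$. If $s_i>u_i$, then $y_i=2\omega_i$ and hence $u_i=1$. In these two cases, and also when $s_i=u_i$, we get $u_i=[s_i]$. If all the $s_i$ are negative, then $y=0$ is forced.

Conversely, let $u$ be a solution. For $i=n,\dots,1$, put $y_i=0$ if $s_i<0$, put $y_i=2\omega_i$ if $s_i>1$, and otherwise put $y_i=\omega_i+\sum_{j>i}W_{ji}y_j$. Then $y\in Y$, and every coordinate of $u$ and of $y$ is optimal for its owner. \qed
\end{proof}

\subsection{Removing the Negative Eigenvalues}\label{negative}
Lemma \ref{le_stack} turns a game of rank two into a symmetric game of rank four, with two positive and two negative eigenvalues. The negative ones correspond to a concave quadratic function, and such a function can be approximated to exponential accuracy by an LP of polynomial size. This phenomenon was found by Ben-Tal and Nemirovski \cite{btn}. We use a version based on the tent map $\Lambda(t)=\min\{2t,2-2t\}$, which comes from Yarotsky \cite{yar} and Beach, Hildebrand and Huchette \cite{bhh}.

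Let $\psi(t)=t(1-t)$. For $t\in[0,1]$ and an integer $r\ge1$, let
\[
\mathcal D_r(t)=\{(w_1,\dots,w_r)\mid 0\le w_j\le\Lambda(w_{j-1})\mbox{ for }1\le j\le r,\mbox{ where }w_0=t\}.
\]
These conditions amount to linear inequalities in $(t,w)$.

\begin{lemma}\label{le_saw}
The maximum of $\sum_{j=1}^r4^{-j}w_j$ over $\mathcal D_r(t)$ lies between $\psi(t)-4^{-r}$ and $\psi(t)$.
\end{lemma}
\begin{proof}
We have $4\psi(t)=\Lambda(t)+\psi(\Lambda(t))$, and the function $s+\psi(s)$ is increasing on $[0,1]$. Hence $4\psi(w_{j-1})\ge w_j+\psi(w_j)$ on $\mathcal D_r(t)$. Iterating this gives
\[
\psi(t)\ \ge\ \sum_{j=1}^r4^{-j}w_j+4^{-r}\psi(w_r),
\]
with equality if $w_j=\Lambda(w_{j-1})$ for all $j$. Since $0\le\psi(w_r)\le1$, the lemma follows. \qed
\end{proof}

\begin{proposition}\label{pr_neg}
Given $(Z,S,c)$, a symmetric positive semidefinite matrix $N$ and $\epsilon>0$, one can construct in polynomial time a game $(Z',S',c')$ with $S'=(S+N)\oplus0$ and the following property. If $(z,w)$ is a symmetric equilibrium of $(Z',S',c')$, then $z\in Z$ and $\gap(z)\le\epsilon$ in $(Z,S,c)$.
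\end{proposition}
\begin{proof}
By $F_3$, write $N=\sum_id_i\ell_i\ell_i^T$ with all $d_i>0$. After rescaling the $\ell_i$ and $d_i$, we may assume that $|\ell_i^Tz|\le\frac12$ on $Z$. Let $D=\sum_id_i$ and $t_i(z)=\frac12+\ell_i^Tz$, and let $r\ge1$ be the least integer with $2^{-r}D\le\epsilon$. Define
\begin{align*}
Z'&=\{(z,w)\mid z\in Z,\ w=(w^i)_i,\ w^i\in\mathcal D_r(t_i(z))\mbox{ for all }i\},\\
\phi(w)&=\tfrac12\textstyle\sum_id_i\sum_{j=1}^r4^{-j}w^i_j,\\
\Phi(z)&=\tfrac12\textstyle\sum_id_i\,\psi(t_i(z))=\tfrac18D-\tfrac12z^TNz .
\end{align*}
Let $c'$ be the coefficient vector of the linear function $c^Tz+\phi(w)$. By Lemma \ref{le_saw}, we have $\phi(w)\le\Phi(z)$ on $Z'$, and every $\tilde z\in Z$ extends to a point $(\tilde z,\tilde w)\in Z'$ with $\phi(\tilde w)\ge\Phi(\tilde z)-\frac124^{-r}D$.

Let $(z,w)$ be a symmetric equilibrium. Take $z'\in Z$, and put $\delta=2^{-r}(z'-z)$ and $\tilde z=z+\delta\in Z$. The deviation to $(\tilde z,\tilde w)$ is not profitable, so
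\[
\delta^T\big((S+N)z+c\big)+\Phi(z+\delta)-\Phi(z)\ \le\ \tfrac124^{-r}D .
\]
Here $\Phi(z+\delta)-\Phi(z)=-\delta^TNz-\frac12\delta^TN\delta$. Moreover $\delta^TN\delta\le4^{-r}D$, because $|\ell_i^T(z'-z)|\le1$. Therefore $\delta^T(Sz+c)\le4^{-r}D$, that is, $(z'-z)^T(Sz+c)\le2^{-r}D\le\epsilon$. \qed
\end{proof}

Once the negative eigenvalues are gone, a non-symmetric equilibrium is as good as a symmetric one.

\begin{lemma}\label{le_psd}
If $S+S^T$ is positive semidefinite and $(z,z')$ is an equilibrium of $(Z,S,c)$, then $z$ is a symmetric equilibrium.
\end{lemma}
\begin{proof}
Both $(z-z')^T(Sz'+c)$ and $(z'-z)^T(Sz+c)$ are non-negative. Their sum is $-(z-z')^TS(z-z')\le0$, so both are zero. Thus $z$ does as well against $z$ as the best response $z'$ does. \qed
\end{proof}

\begin{proposition}\label{pr_sym}
Let $H$ be a symmetric rational matrix with at least $k$ positive eigenvalues. Finding an equilibrium of a bilinear game of rank at most $k$ reduces in polynomial time to finding any equilibrium of a symmetric bimatrix game with sum $H\oplus0$.
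\end{proposition}
\begin{proof}
Write $A+B=\sum_{l=1}^k\alpha^l\beta^{lT}$, and form the game $(Z,S,c)$ of Lemma \ref{le_stack}. By $F_3$ there are rational vectors $v^1,\dots,v^k$ with $v^{lT}Hv^l\ge1$ for all $l$, and $v^{lT}Hv^{l'}=0$ for $l\ne l'$. For $z=(x,y)$ let $Pz=\sum_l(\alpha^{lT}x+\beta^{lT}y)v^l$. Then for all $z$,
\[
z^TP^THPz\ \ge\ \sum_l(\alpha^{lT}x+\beta^{lT}y)^2\ \ge\ 2\sum_l(\alpha^{lT}x)(\beta^{lT}y)\ =\ z^T(S+S^T)z .
\]
Hence both $P^THP$ and $N=\frac12(P^THP-S-S^T)$ are positive semidefinite.

Apply Proposition \ref{pr_neg} with this $N$ and with the $\epsilon_0$ of Lemma \ref{le_round}. The resulting game $(Z',S',c')$ has the positive semidefinite sum $P'^THP'$, where $P'=[P\ \ 0]$. Proposition \ref{pr_sum} turns it into a symmetric bimatrix game with sum $H\oplus0$.

Any equilibrium of this bimatrix game gives an equilibrium of $(Z',S',c')$, and hence a symmetric one by Lemma \ref{le_psd}. Its $z$-part has gap at most $\epsilon_0$ in $(Z,S,c)$. Lemma \ref{le_round} rounds it to an exact equilibrium of the given game. \qed
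\end{proof}

\subsection{The Dichotomy}
\begin{theorem}\label{th_dich}
Fix a rational matrix $C$ and a symmetric rational matrix $H$.
\begin{enumerate}
\item Finding a Nash equilibrium of a bimatrix game with sum $C\oplus0$ takes polynomial time if $\rank(C)\le1$, and is $\PPAD$-complete otherwise.
\item Finding a Nash equilibrium of a symmetric bimatrix game with sum $H\oplus0$ takes polynomial time if $H$ has at most one positive eigenvalue, and is $\PPAD$-complete otherwise. The same holds for finding a symmetric equilibrium.
\end{enumerate}
\end{theorem}
\begin{proof}
The polynomial cases follow from Corollary \ref{co_alg}. Finding an equilibrium of a bimatrix game is in $\PPAD$ \cite{pap}. So is finding a symmetric equilibrium of $(S,S^T)$, since the column strategy in any equilibrium of $(S,I)$ is one \cite{mt}.

By Lemmas \ref{le_closed} and \ref{le_game}, it is $\PPAD$-hard to find an equilibrium of a bilinear game of rank two. If $\rank(C)\ge2$, then Gaussian elimination writes the sum of such a game as $P^TCQ$, and Proposition \ref{pr_sum} gives the first part. If $H$ has at least two positive eigenvalues, then Proposition \ref{pr_sym} with $k=2$ gives the second part. That reduction accepts any equilibrium, and in particular a symmetric one. \qed
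\end{proof}

The theorem applies to every class of games that is defined by a condition on the sum, provided that the condition survives appending zero rows and columns. Unless it is covered by Corollary \ref{co_alg}, such a class contains one of the hard classes above. Taking $H$ to be the $k\times k$ identity matrix gives the following.

\begin{corollary}\label{co_rank}
For every $k\ge2$, finding a Nash equilibrium, or a symmetric one, is $\PPAD$-complete for symmetric bimatrix games of rank $k$. This holds even for games that are zero-sum outside $k$ diagonal cells.
\end{corollary}

\begin{remark}
The reduction of \cite{meh} turns a $k$-dimensional fixed point problem into a game of rank $k+1$, and symmetrization doubles this rank. Lemma \ref{le_embed} avoids the additional one, and Proposition \ref{pr_neg} avoids the doubling. Our hardness results concern exact equilibria, as they must in view of the approximation scheme of \cite{kan}.
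\end{remark}

\section{Rank-1 Games and Uniqueness}\label{unique}
The equilibria of a zero-sum game form a polytope, so uniqueness can be tested by linear programming. We show that this tractability is lost as soon as one cell is not zero-sum. The point is that a single real number, fed back once, can carry a whole subset of the vertices of a graph.

\begin{lemma}\label{le_ind}
Given a graph on the vertices $1,\dots,m$ and an integer $\kappa\ge2$, one can construct in polynomial time a closed circuit with the following properties. Its feedback matrix has one non-zero entry. The point $u=0$ is a solution, at which all the arguments are negative. There is another solution iff the graph has an independent set of size $\kappa$.
\end{lemma}
\begin{proof}
Let $K=2^{m+3}$. The variables are, in this order, $t$, the $r_j$, the $\mu_j$, the $\nu_j$, one $\chi_{ij}$ for each edge $ij$, and $o$. We abbreviate the linear forms $w_0=t$ and $w_j=2w_{j-1}-2r_j$. The equations are
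\[
\begin{array}{lll}
t=[2o-1],\qquad& r_j=[2w_{j-1}-1],\qquad&\mu_j=[Kr_j-1],\\[2pt]
\nu_j=[Kr_j-2],\qquad&\chi_{ij}=[\mu_i+\mu_j-1],\qquad& o=\big[\sum_j\nu_j-m\sum_{ij}\chi_{ij}-\kappa+1\big].
\end{array}
\]
Only the first equation uses feedback, and all the constant terms are negative. This gives the first two properties. Without the first equation, all the variables are continuous functions of $t\in[0,1]$, and $w_j=\Lambda(w_{j-1})$.

Suppose there is no independent set of size $\kappa$, and let $U=\{j\mid\nu_j>0\}$. Note that $\mu_j=1$ for $j\in U$. If $U$ contains an edge $ij$, then $\chi_{ij}=1$ and hence $o=0$. Otherwise $|U|\le\kappa-1$, and again $o=0$. So every solution has $t=0$, and is therefore $u=0$.

Now suppose $U$ is an independent set of size $\kappa$. Put $w_m=\frac12$. Going backwards, put $w_{j-1}=1-w_j/2$ if $j\in U$, and $w_{j-1}=w_j/2$ otherwise. These numbers are multiples of $2^{-m-1}$ in $(0,1)$, and they are the values of the forms $w_j$ at $t^*=w_0$. At $t^*$ we have $r_j=0$ for $j\notin U$, and $r_j=1-w_j\ge2^{-m-1}$ for $j\in U$. So $\mu$ and $\nu$ both equal the indicator vector of $U$, all the $\chi_{ij}$ vanish, and $o=1$. The continuous function $[2o(t)-1]-t$ is thus positive at $t^*$ and non-positive at $1$. It has a zero in $(t^*,1]$, which gives a second solution. \qed
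\end{proof}

\begin{theorem}\label{th_uniq}
For every fixed rational matrix $C\ne0$, it is $\NP$-complete to decide whether a bimatrix game with sum $C\oplus0$ has more than one Nash equilibrium.
\end{theorem}
\begin{proof}
The set of equilibria is a finite union of polytopes, indexed by pairs of supports, whose vertices have polynomial bit length. If the set has more than one point, then two distinct vertices certify this. So the problem is in $\NP$.

For hardness we reduce from {\sc Independent Set}. Lemmas \ref{le_ind} and \ref{le_game} give a bilinear game on boxes that has more than one equilibrium iff the graph has an independent set of size $\kappa$. Its sum has a single non-zero entry, in the row of the variable $o$. Substituting $1-o$ for $o$ changes the sign of this entry, and multiplying both payoffs by a positive number rescales it. So we may assume that it equals a chosen non-zero entry of $C$. By Lemma \ref{le_embed} we obtain a bimatrix game with the same number of equilibria, whose sum is zero apart from this entry.

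Identify the row and the column of this entry with the corresponding row and column of $C$. Add one new strategy for each of the other rows and columns of $C$. For a large number $\Theta$, give the row-player $-\Theta$ when a new row meets an old column, $\Theta$ when an old row meets a new column, and $0$ when both are new. Define the column-player's payoffs in these cells so that the sum, after reordering the strategies, is $C\oplus0$. For a suitable $\Theta$ of polynomial bit length, every new strategy is strictly dominated by every old strategy of the same player. Hence the equilibria do not change. \qed
\end{proof}

In particular, unless $\mathcal P=\NP$, no algorithm lists the extreme equilibria of every rank-1 game in time polynomial in the size of the input and the output. Indeed, such an algorithm would stop in polynomial time on games with one equilibrium, and running it for that long would decide uniqueness.

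\section{Conclusion}
We have extended the polynomial time algorithm for rank-1 games to all games of positive inertia at most one, and shown that this is the exact limit of conditions on the sum of the payoff matrices, unless all of $\PPAD$ can be solved in polynomial time. For bimatrix games the resulting picture has three levels. At rank zero, both finding an equilibrium and testing its uniqueness are easy. At rank one, finding an equilibrium is easy, but deciding whether there is a second one is $\NP$-complete. From rank two on, finding an equilibrium is $\PPAD$-complete, even for symmetric games.

Two questions remain. Our algorithm, like that of \cite{agms}, makes a number of calls to its subproblem that depends on the bit length of the payoffs, and we do not know whether rank-1 games reduce to linear programming in strongly polynomial time. Further, Theorem \ref{th_uniq} concerns general bimatrix games, and we have not determined the complexity of uniqueness for symmetric games of rank one.

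\end{document}
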